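# Counting Prime Orbits in Exponentially Shrinking Windows for Arbitrary Rational Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a local central limit theorem for the multipliers of the primitive periodic orbits of every rational map of degree at least two, apart from the power, Chebyshev and Lattès maps, for which it is false. No expansion is assumed and no iterate is taken. We count the orbits of period $n$ whose multiplier has logarithmic modulus in a prescribed interval and argument in a prescribed arc. The asymptotic formula remains valid when the interval and the arc shrink exponentially in $n$.

## 1. Introduction

The multipliers of periodic orbits are to a rational map what the complex lengths of closed geodesics are to a hyperbolic 3-manifold. Their coarse statistics are understood for every map of degree $d\ge2$. There are about $d^n/n$ orbits of period $n$. They equidistribute towards the measure of maximal entropy [Ly], exponentially fast [DDK, GV], and the mean Lyapunov exponent of the repelling ones converges to the exponent of that measure [BDM]. These results do not say how many multipliers fall in a given small region of the plane.

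In this paper we answer that question without any hypothesis on the critical orbits. The Julia set may contain recurrent critical points, and the map may have indifferent cycles or Herman rings, or be infinitely renormalizable. The only exceptions are the three classical families that are quotients of affine maps.

Earlier theorems of this kind rely on expansion. Petkov and Stoyanov [PS] counted closed orbits of hyperbolic flows in exponentially shrinking intervals. For hyperbolic rational maps, Oh and Winter [OW] proved a prime orbit theorem with holonomies. Sharp and Stylianou [SS] used their estimates to obtain a local limit theorem for the multipliers of such maps in subexponentially shrinking windows. Li and Shi [LS] allowed critical points by passing to high iterates of expanding Thurston maps, with Hölder potentials satisfying a strong non-integrability condition. Their theorem does not reach multipliers, since $\log|f'|$ is unbounded when the Julia set contains a critical point. It treats other potentials and non-rational maps, and is not contained in our results.

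### 1.1. Main results

Let $f$ be a rational map of degree $d\ge2$ with Julia set $J$. We call $f$ *exceptional* if it is a Lattès map or is conjugate to $z^{\pm d}$ or to plus or minus a Chebyshev polynomial.

Let $\mathfrak P_n(f)$ be the set of periodic orbits of exact period $n$, and let $\lambda(\tau)$ be the multiplier of $\tau$. We disregard the finitely many orbits with $\lambda(\tau)=0$. For $\alpha\in\mathbb R$, an interval $I$ and an arc $S\subseteq\mathbb S^1$, put
$$\pi_f(n;\alpha,I,S)=\operatorname{card}\bigl\{\tau\in\mathfrak P_n(f):\ \log|\lambda(\tau)|-n\alpha\in I,\ \ \lambda(\tau)/|\lambda(\tau)|\in S\bigr\}.$$
The length $|S|$ is normalized so that $|\mathbb S^1|=1$. If $J$ lies in a circle, all repelling multipliers are real, and *in that case the only arc allowed is $S=\mathbb S^1$*.

For an invariant probability measure $\mu$ on $J$, let $h_\mu$ be its entropy and $\chi_\mu=\int\log|f'|\,d\mu$. Define
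$$P(t)=\sup_\mu\,(h_\mu-t\chi_\mu),\qquad E(t)=\sup_\mu\,(-t\chi_\mu).$$
The set where $P>E$ is an open interval $(t_-,t_+)$ containing $0$, and $P$ is affine on each component of its complement [PR, Proposition 2.1].

**Theorem 1.1.** *Let $f$ be a non-exceptional rational map of degree at least two. Then $P$ is real-analytic on $(t_-,t_+)$, with $P'<0<P''$. Denote*
$$\alpha_t=-P'(t),\qquad \sigma_t=\sqrt{P''(t)},\qquad H_t=P(t)+t\alpha_t .$$
*For all compact sets $T\subseteq(t_-,t_+)$ and $K\subseteq\mathbb R$ there is $c>0$ such that*
$$\pi_f(n;\alpha_t,I,S)=\frac{|S|\int_Ie^{ty}\,dy}{\sqrt{2\pi}\,\sigma_t}\,\frac{e^{nH_t}}{n^{3/2}}\Bigl(1+O\Bigl(\frac1n\Bigr)\Bigr)+O\bigl(e^{n(H_t-c)}\bigr),$$
*uniformly over $t\in T$, intervals $I\subseteq K$ and arcs $S$. In particular, the main term gives the asymptotics for all windows $I_n\subseteq K$ and $S_n$ with $|I_n||S_n|\ge e^{-cn/2}$.*

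At $t=0$ we describe the distribution of all the multipliers of period $n$, from the scale $\sqrt n$ down to exponentially small scales.

**Theorem 1.2.** *Let $f$ be a non-exceptional rational map of degree $d\ge2$. Let $\chi$ be the Lyapunov exponent of its measure of maximal entropy, and let $\sigma=\sigma_0$. There is $c>0$ such that, uniformly over all intervals $I\subseteq\mathbb R$ and arcs $S$,*
$$\frac n{d^n}\,\pi_f(n;\chi,I,S)=|S|\int_I\frac{e^{-y^2/(2\sigma^2n)}}{\sigma\sqrt{2\pi n}}\,dy+O\Bigl(|S|\min\Bigl\{\frac{|I|}n,\frac1{\sqrt n}\Bigr\}+e^{-cn}\Bigr).$$

Taking $I$ or $S$ to be a point gives quantitative counterparts of the rigidity theorems of Zdunik [Zd] and of Eremenko and van Strien [ES].

**Corollary 1.3.** *For a non-exceptional rational map, the proportion of orbits of period $n$ whose multiplier has a given modulus is $O(e^{-cn})$, uniformly in that modulus. If $J$ does not lie in a circle, the same holds for a given argument.*

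For an exceptional map, all but finitely many orbits satisfy $|\lambda|=d^n$, or all but finitely many satisfy $|\lambda|=d^{n/2}$. So the hypothesis cannot be weakened. The windows cannot shrink superexponentially, since the main term would then tend to zero. For hyperbolic maps $(t_-,t_+)=\mathbb R$, and Theorem 1.1 contains the theorem of [SS].

The analyticity of $P$ is needed to state the formula and is obtained along the way. It was proved for $t<0$ by Makarov and Smirnov [MS], and on $(t_-,t_+)$ under additional hypotheses by Przytycki and Rivera-Letelier [PR].

### 1.2. Strategy and organization

We replace the Markov partition by a free semigroup of inverse branches on one small disc. The main point is that its generators have exponential tails, and that it codes, exactly once, all but an exponentially small part of the relevant periodic orbits.

To prove this we use hyperbolic times [Al] in a metric with cylindrical ends at the critical points. Orbit segments that never reach a fixed large scale carry almost no entropy; this plays the role of the count of bad pull-backs in [PR]. Segments that reach the large scale but do not return to the disc have summable weight, and a renewal inequality improves summability to exponential decay. Our construction of the base of the semigroup adapts those of nice and nested sets [Dob, Pi]. For Hölder potentials, inducing schemes for arbitrary rational maps were built in [SUZ].

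Near frequency zero, the partition functions of the coded orbits are controlled by a Fredholm determinant, following Ruelle [Ru]. All other frequencies require an estimate of Dolgopyat type [Dol], which we prove by a martingale argument that needs no doubling property. Related estimates appear in [OW], in [AGY, LP] for infinite alphabets, and in [ARW] for non-doubling measures. The non-degeneracy conditions follow from theorems of Ritt and of Eremenko and van Strien. The final Fourier inversion follows the pattern of [SS, LS].

Section 2 recalls background and Section 3 fixes the standing choices. Section 4 constructs the coding. Section 5 estimates the partition functions, and Section 6 proves the main theorems. The Dolgopyat estimate is proved in Appendix A.

## 2. Preliminaries

### 2.1. Notation

Unless stated otherwise, distances, balls and $|f'|$ refer to the spherical metric, scaled so that the sphere has diameter $1$. We write $\mathbf i$ for the imaginary unit, $\mathbb D_r=\{|z|<r\}$, $\mathbb D=\mathbb D_1$, and $\operatorname{Crit}$ for the critical set of $f$.

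For a point $x$ we put $x_j=f^j(x)$. Let $\operatorname{Fix}_n=\{x\in J:x_n=x\}$, and let $\lambda_n(x)=(f^n)'(x)$ for $x\in\operatorname{Fix}_n$.

The positive constants $C$ and $c$ may change from line to line, and $A\asymp B$ means $C^{-1}B\le A\le CB$.

If $(u_j)_{j\in\mathbb Z}$ is a periodic sequence of positive numbers with geometric mean $e^\vartheta$, then for some $m$,
$$u_{m-1}\cdots u_{m-i}\ge e^{\vartheta i}\quad\text{for all }i\ge1.\tag{2.1}$$
Indeed, take $m$ maximizing the periodic function $u_0\cdots u_{m-1}e^{-\vartheta m}$.

### 2.2. Thermodynamic formalism

The function $P$ is finite, convex and non-increasing, with $P(0)=\log d$; see [PR]. Ruelle's inequality and $\chi_\mu\ge0$ give $P(2)\le0$. By the definition of $E$,
$$|\lambda_n(x)|^{-t}\le e^{nE(t)}\qquad(x\in\operatorname{Fix}_n).\tag{2.2}$$

For a transitive expanding repeller $X\subseteq J$, the topological pressure of $-t\log|f'|$ on $X$ is
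$$P_X(t)=\limsup_{n\to\infty}\frac1n\log\sum_{x\in X\cap\operatorname{Fix}_n}|\lambda_n(x)|^{-t},$$
and $P_X\le P$ by the variational principle.

**Theorem 2.1** ([PRS]; see also [PU, Theorem 11.6.1]). *For $t\in(t_-,t_+)$, $P(t)$ is the supremum of $P_X(t)$ over all such $X$.*

### 2.3. Rational maps

If an open set meets $J$, then its images under all sufficiently high iterates contain $J$. A repelling point $x_*$ of period $l$ and multiplier $\lambda_*$ has a *Poincaré function*: a meromorphic function $\Psi$ on $\mathbb C$, injective near $0$, with $\Psi(0)=x_*$ and $f^l(\Psi(z))=\Psi(\lambda_*z)$.

**Theorem 2.2** (Ritt [Ri]; see [ES, Lemma 2]). *If $\Psi$ is periodic, then $f^l$, and hence $f$, is exceptional.*

**Theorem 2.3** (Eremenko and van Strien [ES, Corollary 1 and the paragraph after it]). *If a non-empty relatively open subset of $J$ lies in a smooth curve, then $J$ lies in a circle.*

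**Lemma 2.4.** *For each $\varepsilon>0$ there is $\eta\in(0,1/10)$ such that, for $x\notin\operatorname{Crit}$ and distinct $y,y'\in B(x,\eta\operatorname{dist}(x,\operatorname{Crit}))$,*
$$e^{-\varepsilon/2}|f'(x)|\le\frac{\operatorname{dist}(f(y),f(y'))}{\operatorname{dist}(y,y')}\le e^{\varepsilon/2}|f'(x)|.$$

*Proof.* In stereographic charts centered at a critical point and its image, $f''/f'=O(1/|z|)$. Hence $f'/f'(x)=1+O(\eta)$ on the ball, and the densities of the metric vary by factors $1+O(\eta)$. Away from the critical points the same holds by compactness. ∎

### 2.4. Composition operators

Let $\mathcal B$ be the Hilbert space of square-integrable holomorphic functions on $\mathbb D_{1/2}^2\subseteq\mathbb C^2$.

**Lemma 2.5** ([Ru, BJ]). *Let $\Gamma:\mathbb D_{1/2}^2\to\mathbb D_{1/3}^2$ be holomorphic, with fixed point $z$, and let $W$ be bounded and holomorphic on $\mathbb D_{1/2}^2$. Then $u\mapsto W\cdot u\circ\Gamma$ is of trace class on $\mathcal B$. Its trace norm is at most $C\|W\|_\infty$, with $C$ absolute, and its trace is $W(z)/\det(1-D\Gamma(z))$.*

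## 3. The Assumptions

The following data are chosen in the order listed and kept for the rest of the paper. Constants may depend on them.

1. $f$ is a non-exceptional rational map of degree $d\ge2$. If $J$ lies in a circle (the *real case*), we conjugate so that $J\subseteq\mathbb R\cup\{\infty\}$. Then $f$ commutes with complex conjugation.

2. $x_*$ is a periodic point of period $l$ and multiplier $\lambda_*$, with $|\lambda_*|\ge200$, whose orbit avoids the forward orbits of the critical points. For $i\ge1$, $\gamma_i$ is the local inverse of $f^i$ that sends $x_*$ into its own orbit, and $|\gamma_i'(x_*)|<1$.

3. $\Omega$ is a ball about $x_*$ of radius less than $1/10$ on which all $\gamma_i$ are defined and $1$-Lipschitz, and $\gamma_l$ is a strict contraction. Moreover $\gamma_i(\Omega)\cap\Omega=\emptyset$ unless $l\mid i$.

4. $\Psi$ is a Poincaré function at $x_*$ that maps $\mathbb D_2$ injectively into $\Omega$. In the real case it commutes with conjugation. **We identify $\mathbb D$ with $\Psi(\mathbb D)$.** Thus $x_*=0$ and $\gamma_l(z)=z/\lambda_*$. Derivatives of self-maps of $\mathbb D$ are taken in this coordinate.

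5. $\Sigma$ is the set of $y\in J$ for which there are no $k\ge0$ and $x\in\Omega$ with $f^k(x)=y$ and $(f^k)'(x)\ne0$.

6. $t_0\in(t_-,t_+)$ and $0<6\varepsilon<P(t_0)-E(t_0)$. The number $\eta$ is given by Lemma 2.4.

7. $\delta\in(0,1/10)$ is small enough for Lemma 4.2 below, and $\operatorname{dist}(\mathbb D,\Sigma)>\delta$. Every set of diameter at most $2\delta$ that meets $\mathbb D_{1/2}$ lies in $\mathbb D$ and has Euclidean diameter at most $1/100$. We put
$$R=\eta\delta,\qquad J^*=\{y\in J:\operatorname{dist}(y,\Sigma)\ge R\}.$$

A point as in (2) exists. An infinite transitive expanding repeller has infinitely many cycles with large multiplier, only finitely many cycles meet the critical orbits, and (2.1) selects the point on the cycle.

If $f^k(\Omega)\supseteq J$, then $\Sigma$ consists of critical values of $f^k$, so it is finite. It is disjoint from $\Omega$, and it contains every unramified iterated preimage of each of its points; compare [MS]. If $\Sigma$ is empty, then $J^*=J$.

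## 4. Symbolic dynamics for rational maps

### 4.1. Hyperbolic segments

Put $q(x)=\min\{\delta,\operatorname{dist}(x,\operatorname{Crit})\}$. A *segment* is a pair $(x,n)$ with $x\in J$, $n\ge1$ and $x_0,\dots,x_n\notin\operatorname{Crit}$. Define the multiplicative cocycle
$$D_n(x)=|(f^n)'(x)|\,q(x)/q(x_n).$$
The segment $(x,n)$ is

- *hyperbolic* if $D_{n-j}(x_j)\ge e^{\varepsilon(n-j)}$ for $0\le j<n$;
- *good* if it is hyperbolic and $q(x_n)=\delta$;
- *simple* if no $(x,m)$ with $0<m<n$ is good.

Terminal parts and concatenations of hyperbolic segments are hyperbolic. A good segment has $|(f^n)'(x)|\ge1$.

**Lemma 4.1.** *If $(x,n)$ is good, then $f^n$ has a holomorphic inverse $G$ on $B(x_n,R)$ with $G(x_n)=x$. For $0\le j\le n$, the Lipschitz constant of $f^j\circ G$ is at most $e^{-\varepsilon(n-j)/2}q(x_j)/\delta\le1$. If moreover $x\in J^*$, then $x_n\in J^*$.*

*Proof.* Let $L_j=e^{\varepsilon(n-j)/2}/|(f^{n-j})'(x_j)|$. Hyperbolicity gives $L_j\le e^{-\varepsilon(n-j)/2}q(x_j)/\delta$, so $RL_j\le\eta q(x_j)$. By Lemma 2.4, $f$ maps $B(x_j,RL_j)$ injectively onto a set containing $B(x_{j+1},RL_{j+1})$, and its inverse has Lipschitz constant at most $L_j/L_{j+1}$. Composing these inverses gives $G$. If $B(x_n,R)$ contained a point of $\Sigma$, then $G$ would send it to a point of $\Sigma\cap B(x,R)$. ∎

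An *$n$-cluster* is a subset of $J$ in which any two points $x,x'$ satisfy $\operatorname{dist}(x_j,x'_j)<\eta q(x_j)$ for $0\le j<n$. For such points, Lemma 2.4 gives
$$\operatorname{dist}(x_n,x_n')\ge e^{-\varepsilon n/2}|(f^n)'(x)|\operatorname{dist}(x,x').\tag{4.1}$$
So $f^n$ is injective on an $n$-cluster, and an $n$-cluster contains at most one $x\in\operatorname{Fix}_n$ with $|\lambda_n(x)|\ge e^{\varepsilon n}$.

**Lemma 4.2.** *If $\delta$ is small enough in terms of $f,\varepsilon,\eta$, then the points $x$ for which $(x,n)$ is simple and $|(f^n)'(x)|\ge1$ can be covered by at most $Ce^{5\varepsilon n}$ $n$-clusters.*

*Proof.* Let $0=m_0<\dots<m_k=n$ consist of $0$, $n$ and the times $m<n$ for which $(x,m)$ is hyperbolic. Put $\ell_i=m_{i+1}-m_i$. Hyperbolic times are those at which $e^{-\varepsilon m}D_m(x)$ is at least as large as all its earlier values. Hence
$$D_j(x_{m_i})\le e^{\varepsilon j}\qquad(0\le j<\ell_i).\tag{4.2}$$

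Since the segment is simple, $x_{m_i}$ is within $\delta$ of $\operatorname{Crit}$ for $0<i<k$. Critical points in $J$ are not periodic. So, given $L$, we may take $\delta$ so small that an orbit in $J$ visits the $\delta$-ball about each critical point at most once in $L$ consecutive steps. Then $k\le2d(n/L+1)$.

For $i<k$, define the integer $r_i\ge0$ by $e^{-r_i-1}<\operatorname{dist}(x_{m_i},\operatorname{Crit})\le e^{-r_i}$. There is an integer $C_1$, depending only on $f$, with $|f'|\le e^{C_1}\operatorname{dist}(\cdot,\operatorname{Crit})$. As $|(f^n)'(x)|\ge1$, it follows that $\sum_i r_i\le C_1n$.

For $0<i<k$, partition the closed $e^{-r_i}$-neighborhood of $\operatorname{Crit}$ into at most $C_2\eta^{-2}e^{4\varepsilon\ell_i}$ pieces of diameter less than $\eta e^{-r_i-1-2\varepsilon\ell_i}$, where $C_2$ depends only on $d$. For $i=0$ use pieces smaller by a factor $\delta$. In both cases the piece containing $x_{m_i}$ has diameter less than $\eta q(x_{m_i})e^{-2\varepsilon\ell_i}$.

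Suppose $x$ and $x'$ have the same $m_i$, the same $r_i$ and the same pieces. Induction on $j<\ell_i$, using Lemma 2.4 and (4.2), gives
$$\operatorname{dist}(x_{m_i+j},x'_{m_i+j})<\eta q(x_{m_i+j})D_j(x_{m_i})e^{\varepsilon j/2-2\varepsilon\ell_i}\le\eta q(x_{m_i+j}).$$
So points with the same data form an $n$-cluster. The number of possible data is at most
$$\delta^{-2}e^{4\varepsilon n}\sum_{k\le2d(n/L+1)}\binom nk\binom{C_1n+k}k(C_2\eta^{-2})^k.$$
This is $O(e^{5\varepsilon n})$ if $L$ is large in terms of $f,\varepsilon,\eta$. ∎

### 4.2. A free semigroup of inverse branches

A *branch of order $n$* is a holomorphic map $g:\mathbb D\to\widehat{\mathbb C}$ with $f^n\circ g=\mathrm{id}$. Its image is a component of $f^{-n}(\mathbb D)$. Two branches of the same order are equal or have disjoint images.

We call $g$ *admissible* if, for each $1\le i\le n$, the branch $f^{n-i}\circ g$ either equals $\gamma_i$ or has image of diameter less than $R$. An admissible branch $g$ of order $n\ge1$ has the following properties.

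- **(A1)** $f^j\circ g$ is admissible for $j\le n$.
- **(A2)** If $h$ is admissible and $h(\mathbb D)\subseteq\mathbb D$, then $g\circ h$ is admissible.
- **(A3)** If $g(\mathbb D)$ meets $\mathbb D_{1/2}$, then it lies in $\mathbb D$ and has Euclidean diameter at most $1/100$.
- **(A4)** $|(f^n)'(g(0))|\ge1$. There is a constant $k_0\ge1$ such that $\operatorname{diam}g(\mathbb D)<R$ whenever $n\ge k_0$.
- **(A5)** If $g(\mathbb D)$ has diameter less than $R$ and lies in the domain of a map $G$ from Lemma 4.1, then $G\circ g$ is admissible.

For (A2), note that either $\operatorname{diam}h(\mathbb D)<R$, and then $\operatorname{diam}\gamma_i(h(\mathbb D))<R$, or $h=\gamma_k$ with $l\mid k$, and then $\gamma_i\circ h=\gamma_{i+k}$. For $g\ne\gamma_n$, the first part of (A4) is the Schwarz lemma on $B(x_*,R)$. The other statements follow directly from the Assumptions and Lemma 4.1.

**Lemma 4.3.** *There is an open set $V$ with $\mathbb D_{1/4}\subseteq V\subseteq\mathbb D_{0.26}$ such that, for each admissible $g$ of positive order, $g(\mathbb D_{1/2})$ is contained in $V$ or disjoint from $V$.*

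*Proof.* Let $O$ be the union of all the sets $g(\mathbb D_{1/2})$ in question. We claim that a connected union $X$ of finitely many of them lies in $g(\mathbb D)$, where $g$ is one of the branches involved having least order $m$.

We use induction on the largest order. By (A1), the connected set $f^m(X)$ is the union of $\mathbb D_{1/2}$ and a possibly empty finite union $X'$ of sets of the same kind, with smaller largest order. Each component of $X'$ meets $\mathbb D_{1/2}$, so it lies in $\mathbb D$ by the induction hypothesis and (A3). Thus $X$ is a connected subset of $f^{-m}(\mathbb D)$ meeting the component $g(\mathbb D)$. This proves the claim.

By the claim and (A3), each component of $O$ that meets $\mathbb D_{1/4}$ has Euclidean diameter at most $1/100$. Let $V$ be the union of $\mathbb D_{1/4}$ and these components. ∎

Let $\mathcal G$ be the set of admissible branches of positive order with $g(\mathbb D_{1/2})\subseteq V$. By (A2) it is a semigroup. Let $\{g_a\}_{a\in\mathcal A}$ be its elements that are not compositions of two of its elements, and let $n_a$ be the order of $g_a$. One of them is $g_{a_*}=\gamma_l$.

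For a word $w=a_1\cdots a_m$ in the alphabet $\mathcal A$, write
$$|w|=m,\qquad g_w=g_{a_1}\circ\dots\circ g_{a_m},\qquad n_w=n_{a_1}+\dots+n_{a_m}.$$
Put $U=\overline{\mathbb D}_{1/2}$. By (A3), elements of $\mathcal G$ map $\mathbb D$ into $\mathbb D_{1/3}$. The estimates of Cauchy and Koebe give, on $U$,
$$|g_w'|\asymp|g_w'(0)|,\qquad C^{-n_w}\le|g_w'|\le50^{-|w|},\qquad|(\log g_w')'|+|(\log g_w')''|\le C.\tag{4.3}$$

For non-empty $w$, the map $g_w$ has a unique fixed point $z_w$, and $z_w\in V$. We call a periodic point *coded* if its orbit contains some $z_w$. Let $\operatorname{Fix}_n^*$ be the set of coded points of $\operatorname{Fix}_n$.

**Lemma 4.4.** *The semigroup $\mathcal G$ is freely generated by the $g_a$. For every function $\psi$ on $\mathbb C\setminus\{0\}$,*
$$\sum_{x\in\operatorname{Fix}_n^*}\psi(\lambda_n(x))=\sum_{w:\,n_w=n}\frac n{|w|}\,\psi\bigl(1/g_w'(z_w)\bigr).\tag{4.4}$$

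*Proof.* Every element is a composition of generators, by induction on the order. Suppose $g_a\circ g=g_b\circ\tilde g$ with $g,\tilde g\in\mathcal G\cup\{\mathrm{id}\}$. If $n_a<n_b$, then $h=f^{n_a}\circ g_b$ is admissible and sends $\tilde g(0)\in V$ to $g(0)\in V$. So $h\in\mathcal G$ and $g_b=g_a\circ h$, which is impossible. By symmetry $n_a=n_b$, and then $a=b$ and $g=\tilde g$. This proves freeness.

Let $y=z_w$ have exact period $m$. For each $k\ge1$, the local inverse of $f^k$ that sends $y$ into its own orbit has the form $f^j\circ g_w^i$. It is therefore an admissible branch $g_{y,k}$, which belongs to $\mathcal G$ if $g_{y,k}(y)\in V$. Hence the elements of $\mathcal G$ fixing $y$ are the powers of $g_{y,m}$. So the points $z_w$ of exact period $m$ correspond bijectively to the primitive words of order $m$.

If $y'=f^k(y)$, with $0<k<m$, is another such point, then
$$g_{y,m}=g_{y',k}\circ g_{y,m-k},\qquad g_{y',m}=g_{y,m-k}\circ g_{y',k},$$
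with both factors in $\mathcal G$. So the two words are cyclic permutations of each other. Conversely, cyclic permutations have their fixed points on the same orbit. Thus coded orbits correspond bijectively to cyclic classes of primitive words.

If $v$ is primitive and $n_v\mid n$, the word $w=v^{n/n_v}$ has $|v|$ distinct cyclic permutations. Their total weight in (4.4) is $|v|n/|w|=n_v$, the number of points on the orbit. ∎

**Lemma 4.5.** *There are a positive multiple $i_0$ of $l$, a finite set $\mathcal F$ of local inverses of iterates of $f$, and a finite set $\mathcal H$ of admissible branches such that the following hold.*

(i) *If $g$ is admissible of order $n$ and $\operatorname{dist}(g(0),\Sigma)\ge R/2$, then $\hat g=F\circ g\circ\gamma_{i_0}\in\mathcal G$ for some $F\in\mathcal F$, and $|\hat g'(0)|\asymp|(f^n)'(g(0))|^{-1}$.*

(ii) *If $(x,n)$ is good and $x\in J^*$, then $h(\mathbb D)\subseteq B(x_n,R/4)$ for some $h\in\mathcal H$. Part (i) applies to $g=G\circ h$, and $|\hat g'(0)|\asymp|(f^n)'(x)|^{-1}$.*

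(iii) *The closure of $\{g(0):g\in\mathcal G\}$ contains $J\cap\mathbb D_{1/4}$, and $\gcd\{n_a:a\in\mathcal A\}=1$.*

*Proof.* (i) Each point of the compact set $\{y\in J:\operatorname{dist}(y,\Sigma)\ge R/2\}$ has an unramified iterated preimage in $\Omega$, and hence one in $\mathbb D_{1/4}$. By compactness there are $r>0$ and a finite set $\mathcal F$ with the following property. For each such $y$, some $F\in\mathcal F$, inverse to $f^k$ say, maps $B(y,r)$ into $\mathbb D_{1/4}$ with $|F'|\asymp1$, and $\operatorname{diam}f^j(F(B(y,r)))<R$ for $0\le j\le k$.

Images of admissible branches have diameter at most $1/5$. By the Schwarz lemma we can choose $i_0$ so that $g(\gamma_{i_0}(\mathbb D))\subseteq B(g(0),r)$ for all admissible $g$. Then $\hat g$ is admissible and $\hat g(0)\in V$.

(ii) and (iii). If $f^k(y)=x_*$, then by Assumption (2) there is a local inverse $F_y$ of $f^k$ sending $x_*$ to $y$. For large $j$, the branch $F_y\circ\gamma_{jl}$ is admissible, has order $k+jl$, sends $0$ to $y$, and has arbitrarily small image. Such points $y$ are dense in $J$, and $\mathbb D_{1/4}$ contains one for every large $k$. Since $n_{a_*}=l$, this proves (iii). It also yields $\mathcal H$. The rest of (ii) follows from (A5), the inequality $\operatorname{dist}(G(h(0)),x)<R/4$, and Koebe's theorem for $G$. ∎

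**Lemma 4.6.** *For each real $t$,*
$$\sum_{n_w=n}|g_w'(0)|^t\le C_te^{nP(t)}\qquad\text{and}\qquad\sum_{a\in\mathcal A}e^{-n_aP(t)}|g_a'(0)|^t<\infty.$$

*Proof.* Let $Q$ be the first sum, and assume $Q>0$. The branches in it have disjoint images, so $f^n$ acts on their limit set as a full shift. Take the Bernoulli measure with weights $|g_w'(0)|^t/Q$ and average its first $n$ images under $f$. By (4.3), the resulting invariant measure satisfies $n(h_\mu-t\chi_\mu)\ge\log Q-C$. This gives the first bound.

Consequently $\sum_we^{-\beta n_w}|g_w'(0)|^t<\infty$ for $\beta>P(t)$. By (4.3), this series dominates $\sum_{m\ge1}\bigl(C^{-1}\sum_ae^{-\beta n_a}|g_a'(0)|^t\bigr)^m$, with $C$ independent of $\beta$. So the sum over $a$ is at most $C$. Now let $\beta$ decrease to $P(t)$. ∎

### 4.3. Exponential tails

**Proposition 4.7.** *There are a compact interval $T\subseteq(t_-,t_+)$, with $t_0$ in its interior, and $C,c>0$ such that for all $t\in T$:*

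(i) $\sum_{n_a=n}|g_a'(0)|^t\le Ce^{n(P(t)-c)}$ *for all $n$;*

(ii) *the sum of $|\lambda_n(x)|^{-t}$ over the points $x\in\operatorname{Fix}_n\setminus\operatorname{Fix}_n^*$ with $|\lambda_n(x)|\ge e^{\varepsilon n}$ is at most $Ce^{n(P(t)-c)}$ for all $n$;*

(iii) $\limsup_{n\to\infty}\frac1n\log\sum_{n_w=n}|g_w'(0)|^t=P(t)$.

*Proof.* We first take $t=t_0$. For $X\subseteq J$ define
$$W_n(X)=\inf\sum_{\mathcal C}\ \sup_{x\in\mathcal C}e^{-nP(t)}|(f^n)'(x)|^{-t},$$
where the infimum is over countable covers of $X$ by $n$-clusters $\mathcal C$. This quantity is monotone and subadditive in $X$. Intersecting clusters gives
$$W_{m+n}(X\cap f^{-m}(X'))\le W_m(X)\,W_n(X').\tag{4.5}$$

Call $m\ge1$ a *return* of $x$ if $x_m\in V$ and $x=h(x_m)$ for some admissible $h$ of order $m$. We use two families of sets.

- $X_n$ is the set of $x\in J^*$ such that $(x,n)$ is good and $x$ has no return in $[k_0,n)$.
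- $Y_n$ is the set of $x\in J^*$ such that $(x,n)$ is simple, and either $(x,n)$ is good or $x=g(0)$ for an admissible $g$ of order $n$.

Put $A_n=W_n(X_n)$ and $B_n=W_n(Y_n)$, with $X_0=J^*$ and $A_0=1$.

*Claim 1.* $B_n\le Ce^{-\varepsilon n}$.

Points of $Y_n$ satisfy $|(f^n)'(x)|\ge1$, so Lemma 4.2 applies. By Lemma 4.5 and (4.3), $|(f^n)'(x)|$ is comparable to $|\lambda_{n'}(z)|$ for some $z\in\operatorname{Fix}_{n'}$ with $n'=n+O(1)$. Hence (2.2) gives $|(f^n)'(x)|^{-t}\le Ce^{nE(t)}$. The claim follows since $P(t)-E(t)>6\varepsilon$.

*Claim 2.* $\sum_nA_n<\infty$.

To $x\in X_n$ attach the element $\hat g=F\circ G\circ h\circ\gamma_{i_0}$ of Lemma 4.5(ii), where $F$ inverts $f^k$. We show that its word has bounded length.

Suppose $\hat g=g_1\circ g_2\circ g_3$ in $\mathcal G$, where $g_1$ and $g_1\circ g_2$ have orders $k+m$ and $k+m'$, with $k_0\le m<m'\le n$. Let $Z=G(B(x_n,R))$. The set $f^{m'}(Z)$ has diameter at most $2R$ and contains $g_3(0)\in V$, so it lies in $\mathbb D_{1/2}$. The connected set $Z$ meets the image of the branch $f^k\circ g_1\circ g_2$ of order $m'$, and so is contained in it. Hence
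$$x=f^k\circ g_1\circ g_2(x_{m'}),\qquad x_m=g_2(x_{m'})\in V.$$
So $m$ is a return of $x$, a contradiction. Thus at most one prefix of the word has order in $[k+k_0,k+n]$. As $\hat g$ has order $n+O(1)$, the word has length at most a constant $M$.

Suppose $x,x'\in X_n$ give the same $F$, $h$ and $\hat g$. Then $\operatorname{dist}(x_n,x_n')<R/2$. Their maps $G$ agree on $h(\mathbb D)$, and hence on the connected intersection of their domains. So $x'=G(x_n')$, and Lemma 4.1 shows that such points form an $n$-cluster. The triple $(F,h,\hat g)$ also determines $n$. By Lemma 4.6,
$$\sum_{n\ge1}A_n\le C\sum_{|w|\le M}e^{-n_wP(t)}|g_w'(0)|^t<\infty.$$

*Claim 3.* $A_n\le Ce^{-cn}$.

Let $x\in X_n$, and let $(x,m)$ be good with $m<n$. Clearly $x\in X_m$. We check that $x_m\in X_{n-m}$. By Lemma 4.1, $x_m\in J^*$. If $k\ge k_0$ were a return of $x_m$, then (A4) and (A5) would make $m+k$ a return of $x$. So $x_m$ has no return in $[k_0,n-m)$.

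Choose $N\ge1$ with $\sum_{m\ge N}A_m<1$. For $m\ge N$, let $X_m'$ be the set of $x\in X_m$ for which no $(x,j)$ with $N\le j<m$ is good, and put $A_m'=W_m(X_m')\le A_m$. Cut a segment of $X_n$ at its first good time that is at least $N$. Cut a segment of $X'_m$ at its last good time before $N$, or at $0$ if there is none. By (4.5), for $n,m\ge N$,
$$A_n\le\sum_{m=N}^nA_m'A_{n-m},\qquad A_m'\le\sum_{j<N}A_jB_{m-j}\le Ce^{-\varepsilon m}.$$
By dominated convergence, $\sum_{m\ge N}A_m'e^{cm}\le1$ for some $c>0$. Induction on $n$ then gives $A_ne^{cn}\le\max_{j<N}A_je^{cj}$. This proves the claim.

*Proof of (i) at $t_0$.* Let $n_a=n$ and $x=g_a(0)\in V\cap J^*$. If $m<n$ were a return of $x$, with branch $h$, then $g_a=h\circ(f^m\circ g_a)$ with both factors in $\mathcal G$. So there is no such return. Cutting at the last good time $j<n$, or at $j=0$, gives $x\in X_j\cap f^{-j}(Y_{n-j})$. The points $g_a(0)$ with $n_a=n$ are distinct preimages of $x_*$, so no two lie in one $n$-cluster. The sum in (i) is therefore at most $Ce^{nP(t)}\sum_{j<n}A_jB_{n-j}$, and Claims 1 and 3 apply.

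*Proof of (ii) at $t_0$.* By (2.1), each orbit in question contains a point $x$ with $(x,n)$ hyperbolic. If $(x,m)$ is good for some $0<m<n$, then $(x_m,n)$ is good, being a terminal part of the concatenation of $(x,n)$ and $(x,m)$. So we may choose $x$ on the orbit with $(x,n)$ either simple or good.

By Lemma 4.2 and (4.1), at most $Ce^{5\varepsilon n}$ orbits are of the first kind. By (2.2), they contribute at most $Cne^{n(P(t)-\varepsilon)}$.

Now let $(x,n)$ be good. Its map $G$ is a contraction of $B(x,R)$ fixing $x$. If $x\notin J^*$, then iterating $G$ on a point of $\Sigma$ shows that $x\in\Sigma$. These orbits contribute at most $Cne^{nE(t)}$.

Suppose $x\in J^*$ has a return $m\ge k_0$, with branch $h$. By (A5) and (A1), $f^m\circ G\circ h$ is admissible. It fixes $x_m\in V$, so $x$ is coded. Hence the remaining points $x$ lie in $X_n$. By (4.1) their orbits contribute at most $nA_ne^{nP(t)}$, and Claim 3 applies.

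The derivatives in (i) and (ii) lie between $C^{-n}$ and $C^n$, and $P$ and $E$ are continuous. So both estimates persist, with a smaller $c$, on an interval $T$ about $t_0$ on which also $P-E>6\varepsilon$.

*Proof of (iii).* The upper bound is Lemma 4.6. By Theorem 2.1, take a repeller $X$ with $P_X(t)$ arbitrarily close to $P(t)$. Since $P_X(2)\le0$, for large $n$ at most $e^{3\varepsilon n}$ points of $X\cap\operatorname{Fix}_n$ have $|\lambda_n|<e^{\varepsilon n}$. By (2.2), their weight is at most $e^{n(P(t)-3\varepsilon)}$. Together with (ii), this shows that the coded points of $X$ already have growth rate $P_X(t)$. Now apply (4.4) and (4.3). ∎

## 5. Pressure function and partition function estimates

From now on $t\in T$, and all constants are uniform in $t$. Let $\Xi=\mathbb R+\mathbf i\mathbb Z$, except that $\Xi=\mathbb R$ in the real case. For $s\in\mathbb C$ and $k\in\mathbb Z$, define the partition function
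$$Z_n(s,k)=\sum_{x\in\operatorname{Fix}_n^*}\frac{|\lambda_n(x)|^{-s}\,(\lambda_n(x)/|\lambda_n(x)|)^{-k}}{|1-\lambda_n(x)^{-1}|^2}.$$
The denominators are comparable to $1$ and will be removed in Section 6.

### 5.1. Normalized Ruelle operators

Let $\Lambda_m(\beta)=\sum_{|w|=m}e^{-\beta n_w}|g_w'(0)|^t$. This is finite for $\beta>P(t)-c$ by Proposition 4.7(i), and $\Lambda_{m+m'}\asymp\Lambda_m\Lambda_{m'}$. Hence $\Lambda_m(\beta)\asymp e^{m\mathcal P(\beta)}$ for a finite convex, and so continuous, function $\mathcal P$. By Proposition 4.7(iii), $\sum_m\Lambda_m(\beta)$ converges for $\beta>P(t)$ and diverges for $\beta<P(t)$. Therefore
$$\Lambda_m(P(t))\asymp1.\tag{5.1}$$

Let $Lu=\sum_ae^{-n_aP(t)}|g_a'|^t\,u\circ g_a$. By (4.3) and (5.1), the functions $L^m1$ are comparable to $1$ and bounded in $C^2(U)$. A limit of their Cesàro averages is a function $\varrho\in C^1(U)$ with $L\varrho=\varrho$, $\varrho\asymp1$ and $|\nabla\varrho|\le C$. Define
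$$p_w=e^{-n_wP(t)}|g_w'|^t\,\frac{\varrho\circ g_w}\varrho.$$
Then $p_{vw}=(p_v\circ g_w)\,p_w$, and for some $c>0$,
$$\sum_{|w|=m}p_w=1,\qquad|\nabla\log p_w|\le C,\qquad\sum_{|w|=m}p_w(0)e^{cn_w}\le C^m.\tag{5.2}$$

For $\xi=b+\mathbf ik\in\Xi$ and $\theta\in\mathbb R$, put
$$\phi_w=\theta n_w+b\log|g_w'|+k\arg g_w',\qquad\Pi_w=p_we^{\mathbf i\phi_w},\qquad\mathcal Lu=\sum_{a\in\mathcal A}\Pi_a\,u\circ g_a.$$
Thus $\Pi_{vw}=(\Pi_v\circ g_w)\Pi_w$ and $\mathcal L^mu=\sum_{|w|=m}\Pi_w\,u\circ g_w$. The next estimate is proved in Appendix A.

**Theorem 5.1.** *For each $b_0\in(0,1)$ there are $C,c>0$ such that, for all $\theta\in\mathbb R$, $\xi\in\Xi$ with $|\xi|\ge b_0$, $u\in C^1(U)$ and $m\ge0$,*
$$\|\mathcal L^mu\|_\infty\le C|\xi|e^{-cm}\bigl(\|u\|_\infty+|\xi|^{-1}\|\nabla u\|_\infty\bigr).$$

### 5.2. Decay estimates of the partition function

**Proposition 5.2.** *For each $b_0\in(0,1)$ there are $C,c>0$ such that, for all $n$ and all $\xi=b+\mathbf ik\in\Xi$ with $|\xi|\ge b_0$,*
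$$|Z_n(t+\mathbf ib,k)|\le C|\xi|\,e^{n(P(t)-c)}.$$

*Proof.* Let $\Gamma_m(\theta)=\sum_{|w|=m}\Pi_w(z_w)\,|1-g_w'(z_w)|^{-2}$. By (4.4),
$$e^{-nP(t)}Z_n(t+\mathbf ib,k)=\sum_{m=1}^n\frac nm\cdot\frac1{2\pi}\int_0^{2\pi}\Gamma_m(\theta)e^{-\mathbf in\theta}\,d\theta.$$
The integral selects the words with $n_w=n$, so by (5.2) it is at most $C^me^{-cn}$ in modulus. This disposes of the terms with $m\le c'n$, for a small $c'>0$.

For the other terms, write $w=vv'$ with $|v|=\lfloor m/2\rfloor$. Then $|z_w-g_v(0)|\le50^{-|v|}$, and $|\nabla\Pi_w|\le C|\xi|p_w(0)$. Hence
$$\Gamma_m(\theta)=\sum_{|v|=\lfloor m/2\rfloor}\bigl(\mathcal L^{m-|v|}\Pi_v\bigr)(g_v(0))+O\bigl(|\xi|\,50^{-m/2}\bigr).$$
By Theorem 5.1, the term indexed by $v$ is $O(|\xi|e^{-cm}p_v(0))$. So $|\Gamma_m(\theta)|\le C|\xi|e^{-cm}$. Summing over $c'n<m\le n$ completes the proof. ∎

### 5.3. The pressure function

**Proposition 5.3.** *After shrinking $T$ about $t_0$, there is $b_0\in(0,1)$ such that $P$ extends holomorphically to a neighborhood of $T+\mathbf i[-b_0,b_0]$ and*
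$$Z_n(t+\mathbf ib,0)=e^{nP(t+\mathbf ib)}+O\bigl(e^{n(P(t)-c)}\bigr)\qquad(|b|\le b_0).\tag{5.3}$$
*Moreover, $P''>0$ on $T$.*

*Proof.* Define an operator on $\mathcal B$ by
$$\mathcal K_{s,\zeta}u(z_1,z_2)=\sum_a\zeta^{n_a}\exp\Bigl(\tfrac s2\bigl(\log g_a'(z_1)+\overline{\log g_a'(\bar z_2)}\bigr)\Bigr)\,u\bigl(g_a(z_1),\overline{g_a(\bar z_2)}\bigr).$$
For bounded $s$, Lemma 2.5 and (4.3) bound the trace norm of the $a$-th term by $C|\zeta|^{n_a}|g_a'(0)|^{\operatorname{Re}s}$. Put $\zeta_t=e^{-P(t)}$. By Proposition 4.7(i), the determinant $\mathcal D(s,\zeta)=\det(1-\mathcal K_{s,\zeta})$ is holomorphic for $s$ near $t_0$ and $|\zeta|<e^c\zeta_{t_0}$. By Lemma 2.5 and (4.4), for small $\zeta$,
$$-\log\mathcal D(s,\zeta)=\sum_{m\ge1}\frac{\operatorname{tr}\mathcal K_{s,\zeta}^m}m=\sum_{n\ge1}\frac{\zeta^n}nZ_n(s,0).\tag{5.4}$$

For real $s=t$, the last series has non-negative coefficients and converges for $|\zeta|<\zeta_t$. It diverges at $\zeta_t$, because $\operatorname{tr}\mathcal K_{t,\zeta_t}^m\asymp1$ by (5.1). So $\mathcal D(t,\cdot)$ has no zero in the open disc and vanishes at $\zeta_t$.

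*Claim.* The zero $\zeta_t$ is simple, and it is the only zero on $|\zeta|=\zeta_t$.

Let $u\ne0$ be fixed by $\mathcal K_{t,\zeta}$, where $\zeta=\zeta_te^{\mathbf i\theta}$. The function $\tilde u(z)=u(z,\bar z)/\varrho(z)$ is not identically zero, and it satisfies
$$\tilde u=\sum_{|w|=m}p_w\,e^{\mathbf i\theta n_w}\,\tilde u\circ g_w.$$
In particular it extends continuously to $U$. At a maximum point $z$ of $|\tilde u|$, this convex combination forces $\tilde u(z)=e^{\mathbf i\theta n_w}\tilde u(g_w(z))$ for all $w$. Taking $w=a^j$ and letting $j\to\infty$ shows that $e^{\mathbf i\theta n_aj}$ converges, so $e^{\mathbf i\theta n_a}=1$. By Lemma 4.5(iii), $e^{\mathbf i\theta}=1$.

Taking $a=a_*$ also gives $\tilde u(0)=\tilde u(z)\ne0$. Since no eigenfunction vanishes at the origin, the eigenspace is one-dimensional. There is no Jordan block, since the powers of $L$ are bounded in the supremum norm. Thus $r\mapsto\det(1-r\mathcal K_{t,\zeta_t})$ has a simple zero at $1$. As $n_w\ge|w|$, comparing the trace series gives
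$$\mathcal D(t,r\zeta_t)\ge\det(1-r\mathcal K_{t,\zeta_t})>0\qquad(0<r<1).$$
This proves the claim.

By the claim and Rouché's theorem, there is a disc $|\zeta|\le e^{2c}\zeta_{t_0}$, with a smaller $c$, in which $\mathcal D(s,\cdot)$ has exactly one zero $\zeta(s)$ for all $s$ near $t_0$. This zero depends holomorphically on $s$, and $\zeta(t)=\zeta_t$ for real $t$. So $-\log\zeta(s)$ extends $P$. By (5.4),
$$\sum_{n\ge1}Z_n(s,0)\zeta^n-\frac{\zeta}{\zeta(s)-\zeta}$$
extends holomorphically to that disc, with a bound uniform in $s$. Cauchy's estimate gives (5.3).

Finally, suppose $P''(t)=0$. The function $P$ is not affine near $t$, since otherwise (5.3) would contradict Proposition 5.2. So $P(t+z)-P(t)-P'(t)z=\beta z^j+O(z^{j+1})$ with $\beta\ne0$ and $j\ge3$. The functions
$$b\longmapsto e^{-\mathbf iP'(t)bn^{1-1/j}}\,Z_n(t+\mathbf ibn^{-1/j},0)/Z_n(t,0)$$
are characteristic functions of probability measures on $\mathbb R$. By (5.3) they converge to $\exp(\beta(\mathbf ib)^j)$, which is then a characteristic function by Lévy's theorem. But a characteristic function equal to $1+o(b^2)$ at the origin is constant. This contradiction shows that $P''(t)>0$. ∎

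## 6. Proof of the main theorems

### 6.1. Notation and assumptions

Since $t_0$ was arbitrary, $P$ is real-analytic on $(t_-,t_+)$ with $P''>0$. As $P$ is non-increasing, $\alpha_t>0$. The number $\alpha_t$ lies between $\inf\chi_\mu$ and $\sup\chi_\mu$, so $H_t\ge P(t)-E(t)>0$.

By compactness, it suffices to prove Theorem 1.1 for $t$ near a given $t_0$. In Assumption (6) we take $\varepsilon<\alpha_{t_0}/2$, and we shrink $T$ so that $\alpha_t\ge2\varepsilon$ on $T$. We drop the index $t$ from $\alpha$, $\sigma$ and $H$. Put
$$\varphi(b)=P(t+\mathbf ib)-P(t)+\mathbf i\alpha b=-\tfrac12\sigma^2b^2-\tfrac{\mathbf i}6P'''(t)b^3+O(b^4).$$
Decrease $b_0$ so that $|\varphi(b)+\sigma^2b^2/2|\le\sigma^2b^2/4$ for $|b|\le b_0$. Writing $\lambda=\lambda_n(x)$, define a measure on $\mathbb R\times\mathbb S^1$ and a bounded function on $\mathbb R$ by
$$\nu_n=e^{-nP(t)}\sum_{x\in\operatorname{Fix}_n^*}\frac{|\lambda|^{-t}}{|1-\lambda^{-1}|^2}\,\delta_{(\log|\lambda|-n\alpha,\ \lambda/|\lambda|)},\qquad\omega_n(y)=\frac1{2\pi}\int_{-b_0}^{b_0}e^{\mathbf iby+n\varphi(b)}\,db.$$

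### 6.2. Auxiliary estimates

**Proposition 6.1.** *For all bounded intervals $I$ and all arcs $S$,*
$$\nu_n(I\times S)=|S|\int_I\omega_n(y)\,dy+O\bigl((1+|I|)e^{-cn}\bigr).$$

*Proof.* The Fourier transform of $\nu_n$ is
$$\int e^{-\mathbf iby}z^{-k}\,d\nu_n(y,z)=e^{n(\mathbf i\alpha b-P(t))}Z_n(t+\mathbf ib,k).$$
By Proposition 5.3 it equals $e^{n\varphi(b)}+O(e^{-cn})$ when $k=0$ and $|b|\le b_0$. By Proposition 5.2 it is $O((|b|+|k|)e^{-cn})$ for all other $b+\mathbf ik\in\Xi$.

Let $0<r<1$. By mollification at scale $r$, bound $\mathbf 1_I$ above and below by smooth compactly supported functions $\psi_1$, and $\mathbf 1_S$ by smooth functions $\psi_2$. They take values in $[0,1]$ and differ from the indicators on sets of measure $O(r)$. In the real case take $\psi_2=1$, so that only $k=0$ occurs. The Fourier transforms of $\psi_1$ and $\psi_2$ are bounded by
$$C(1+|I|)r^{-3}(1+|b|)^{-3}\quad\text{and}\quad Cr^{-3}(1+|k|)^{-3}.$$
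Fourier inversion therefore gives
$$\int\psi_1(y)\psi_2(z)\,d\nu_n=\int_{\mathbb S^1}\psi_2\cdot\int_{\mathbb R}\psi_1\omega_n+O\bigl((1+|I|)r^{-6}e^{-cn}\bigr).$$
The main term differs from $|S|\int_I\omega_n$ by $O((1+|I|)r)$. Since $\nu_n$ is positive, the choice $r=e^{-cn/7}$ proves the proposition. ∎

**Lemma 6.2.** (i) *For $y$ in a compact set, $\omega_n(y)=(1+O(1/n))/(\sigma\sqrt{2\pi n})$.*

(ii) *For every bounded interval $I$,*
$$\int_I\Bigl(\omega_n(y)-\frac{e^{-y^2/(2\sigma^2n)}}{\sigma\sqrt{2\pi n}}\Bigr)dy=O\Bigl(\min\Bigl\{\frac{|I|}n,\frac1{\sqrt n}\Bigr\}\Bigr).$$

*Proof.* (i) For $|b|\le b_0$,
$$e^{n\varphi(b)}=e^{-n\sigma^2b^2/2}\bigl(1-\tfrac{\mathbf i}6nP'''(t)b^3\bigr)+O\bigl((nb^4+n^2b^6)e^{-n\sigma^2b^2/4}\bigr).$$
The error integrates to $O(n^{-3/2})$. The cubic term is odd, so its integral against $e^{\mathbf iby}$ is $O(|y|n^{-3/2})$. The first term gives the Gaussian density, up to an exponentially small error.

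(ii) We have $|\int_Ie^{\mathbf iby}dy|\le\min\{|I|,2/|b|\}$. Integrate this against the bound
$$|e^{n\varphi(b)}-e^{-n\sigma^2b^2/2}|\le Cn|b|^3e^{-n\sigma^2b^2/4}$$
on $|b|\le b_0$, and against $e^{-n\sigma^2b^2/2}$ on $|b|>b_0$. ∎

### 6.3. Passage to primitive orbits

*Proof of Theorem 1.1.* Say that $x\in\operatorname{Fix}_n$ is *in the window* if $\log|\lambda|-n\alpha\in I$ and $\lambda/|\lambda|\in S$. Such points have $|\lambda|\asymp e^{n\alpha}$, so $|\lambda|\ge e^{\varepsilon n}$ for large $n$. For large $n$, all orbits counted by $\pi_f$ are likewise repelling, and so lie in $J$.

The function $e^{ty}\mathbf 1_I(y)$ is bounded, and its superlevel sets are subintervals of $K$. Integrating Proposition 6.1 over these sets gives
$$e^{-nH}\sum_{\substack{x\in\operatorname{Fix}_n^*\\ \text{in the window}}}|1-\lambda^{-1}|^{-2}=\int_{I\times S}e^{ty}\,d\nu_n=|S|\int_Ie^{ty}\omega_n(y)\,dy+O(e^{-cn}).$$
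The sum on the left differs from $n\,\pi_f(n;\alpha,I,S)$ in three ways.

- Each summand is $1+O(e^{-\varepsilon n})$ instead of $1$.
- Points that are not coded are missing. By Proposition 4.7(ii), the window contains $O(e^{n(H-c)})$ of them.
- Coded points of exact period $m\le n/2$ are included. They satisfy $|\lambda_m(x)|\asymp e^{m\alpha}$. By (5.3), there are at most $Ce^{mt\alpha}Z_m(t,0)\le Ce^{mH}$ of them for each $m$, and so $O(e^{nH/2})$ in total.

Therefore
$$n\,\pi_f(n;\alpha,I,S)=e^{nH}\Bigl(|S|\int_Ie^{ty}\omega_n(y)\,dy+O(e^{-cn})\Bigr),$$
and Lemma 6.2(i) completes the proof. ∎

*Proof of Theorem 1.2.* Take $t=t_0=0$. We have $P(u)\ge\log d-u\chi$ for all real $u$, with equality at $0$. Hence $\alpha_0=\chi$.

By (4.4) and Lemma 4.6 with exponent $2$, at most $Cne^{2\varepsilon n}$ points of $\operatorname{Fix}_n^*$ have $|\lambda|<e^{\varepsilon n}$. Since $6\varepsilon<\log d$, removing the factors $|1-\lambda^{-1}|^{-2}$ changes $\nu_n$ by $O(e^{-cn})$ in total variation. In particular, (5.3) gives
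$$\operatorname{card}\operatorname{Fix}_n^*=d^n\bigl(1+O(e^{-cn})\bigr).$$
The map $f^n$ has at most $d^n+1$ fixed points, and $O(d^{n/2})$ of them have smaller period. Consequently
$$nd^{-n}\pi_f(n;\chi,I,S)=\nu_n(I\times S)+O(e^{-cn}).$$
The measure $\nu_n$ is supported in $|y|\le Cn$, and the Gaussian has exponentially small mass outside this range. So we may assume $|I|\le2Cn$. The theorem now follows from Proposition 6.1 and Lemma 6.2(ii). ∎

## Appendix A. Dolgopyat estimate

This appendix proves Theorem 5.1. We begin with the two non-degeneracy properties. The use of Ritt's theorem in the first follows [ES]; see also [JX].

**Lemma A.1.** *There is a word $v_0$ such that $g_{v_0}''$ has no zero in $U$.*

*Proof.* If $g_w''(0)\ne0$ for some $w$, take $v_0=wa_*^j$ with $j$ large. Otherwise the chain rule gives $g_w''(g_v(0))=0$ for all $v$ and $w$. By Lemma 4.5(iii), every $g_w$ is then affine.

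Choose $w$ with $g_w(0)\ne0$, and let $A=g_w^{-1}$. By analytic continuation, $f^{n_w}\circ\Psi=\Psi\circ A$ on $\mathbb C$. Hence
$$\Psi(A(\lambda_*z))=f^{n_w+l}(\Psi(z))=\Psi(\lambda_*A(z)).$$
So $\Psi$ has the period $(\lambda_*-1)A(0)\ne0$, contradicting Theorem 2.2. ∎

**Lemma A.2.** *There are $c_0>0$ and a finite set $\mathcal E$ of words with the following property. For each word $w$, possibly empty, and each $\omega\in\mathbb S^1$ (with $\omega=\pm1$ in the real case), some $v\in\mathcal E$ satisfies*
$$\bigl|\operatorname{Re}\bigl(\omega(g_{wv}(0)-g_w(0))\bigr)\bigr|\ge c_0|g_w'(0)|.$$

*Proof.* In the real case, each $g_w$ preserves $J\cap\mathbb D\subseteq\mathbb R$ and so is real on the real axis. By Koebe's theorem, any single $v$ with $g_v(0)\ne0$ works.

Otherwise, consider the compact family of univalent maps $F:\mathbb D\to\mathbb C$ with $F(0)=0$ and $|F'(0)|=1$. For each such $F$ there is $v$ with $\operatorname{Re}F(g_v(0))\ne0$. If not, Lemma 4.5(iii) would place a neighborhood of $x_*$ in $J$ inside an analytic arc, contradicting Theorem 2.3. By compactness, finitely many $v$ suffice, with a uniform lower bound. Apply this to $F=\omega(g_w-g_w(0))/|g_w'(0)|$. ∎

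*Proof of Theorem 5.1.* Since $|\xi|\ge b_0$, there is $C_0$ such that $|\nabla\log p_w|+|\nabla\phi_w|\le C_0|\xi|$ on $U$ for all $w$. Put $A=4C_0+4$. Let $N\ge|v_0|$ be a large integer, to be fixed in Claim 2, such that $\kappa=50^{-N}$ satisfies $A\kappa\le1$.

A *block* is a word of length $N$. We single out the blocks $\mathbf a=a_*^{N-|v_0|}v_0$ and $\mathbf b=a_*^N$. Since $g_{a_*}$ is linear,
$$\psi:=\phi_{\mathbf a}-\phi_{\mathbf b}=\text{const}+\operatorname{Re}(\bar\xi\,\Phi),\qquad\Phi=\log g_{v_0}'.$$
The function $\Phi$ is independent of $N$, and $|\Phi'|\ge c$ on $U$ by Lemma A.1.

Say that a positive function $\Theta\in C^1(U)$ *dominates* $u$ if
$$|u|^2\le\Theta,\qquad|\nabla u|\le A|\xi|\sqrt\Theta,\qquad|\nabla\Theta|\le A|\xi|\Theta.$$
For such a pair write $u_w=u\circ g_w$ and $\Theta_w=\Theta\circ g_w$, and define
$$Q=\frac{2u_{\mathbf a}\overline{u_{\mathbf b}}}{\Theta_{\mathbf a}+\Theta_{\mathbf b}},\qquad\Delta=1-\operatorname{Re}(e^{\mathbf i\psi}Q).$$
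Then
$$|Q|\le1,\qquad|\nabla Q|\le3A\kappa|\xi|,\qquad0\le\Delta\le2,\qquad|\nabla\Delta|\le(2C_0+3)|\xi|.\tag{A.1}$$
Let $\beta=\frac14\inf p_{\mathbf b}>0$, the infimum being over $U$ and $t\in T$. Put
$$\widetilde\Theta=\sum_{|w|=N}p_w\Theta_w,\qquad\Theta^+=\widetilde\Theta-\beta\Delta\,p_{\mathbf a}\Theta_{\mathbf a}\ \ge\ \widetilde\Theta/2.$$

*Claim 1.* $\Theta^+$ dominates $\mathcal L^Nu$.

With $F_w=e^{\mathbf i\phi_w}u_w$, we have $|\mathcal L^Nu|^2=\sum_{v,w}p_vp_w\operatorname{Re}(F_v\overline{F_w})$. Always $\operatorname{Re}(F_v\overline{F_w})\le\frac12(\Theta_v+\Theta_w)$. For $\{v,w\}=\{\mathbf a,\mathbf b\}$ it equals $\frac12(1-\Delta)(\Theta_{\mathbf a}+\Theta_{\mathbf b})$. Hence
$$|\mathcal L^Nu|^2\le\widetilde\Theta-p_{\mathbf a}p_{\mathbf b}\Delta(\Theta_{\mathbf a}+\Theta_{\mathbf b})\le\Theta^+.$$
Termwise differentiation, the Cauchy–Schwarz inequality and (A.1) give
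$$|\nabla\mathcal L^Nu|\le(C_0+1)|\xi|\,\widetilde\Theta^{1/2},\qquad|\nabla\Theta^+|\le(2C_0+2)|\xi|\,\widetilde\Theta.$$
The claim follows from $\widetilde\Theta\le2\Theta^+$ and the choice of $A$.

*Claim 2.* One can choose $c_1\in(0,b_0/2)$, $c_2>0$ and $N$ so that the following holds with $r=c_1/|\xi|$. For each $K>1$ there is a finite set $\mathcal V$ of words of a common length $M_0N$, with $\mathcal V$ independent of $t,\theta,\xi,u,\Theta$, such that whenever $r\le|g_w'(0)|\le Kr$, some $v\in\mathcal V$ satisfies $\Delta\ge c_2$ on $g_{wv}(U)$.

Choose $i\ge0$, bounded in terms of $K$, so that $w'=wa_*^i$ satisfies $\rho:=|g_{w'}'(0)|\in(r/|\lambda_*|,r]$. Let $z=g_{w'}(0)$. Apply Lemma A.2 to $w'$ and to the direction $\omega$ of $\bar\xi\Phi'(z)$, which is real in the real case. This gives $v'\in\mathcal E$, and we set $z'=g_{w'v'}(0)$. Then $|z-z'|\le C\rho$, and Taylor's formula gives
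$$c|\xi|\rho-C|\xi|\rho^2\le|\psi(z)-\psi(z')|\le C|\xi|\rho,$$
with constants independent of $N$. Here $\rho\le c_1/b_0$ and $c_1/|\lambda_*|\le|\xi|\rho\le c_1$. For $c_1$ small enough we obtain $|e^{\mathbf i\psi(z)}-e^{\mathbf i\psi(z')}|\ge c_3$, where $c_3>0$ is independent of $N$ and $K$.

By (A.1), $|Q(z)-Q(z')|\le CA\kappa c_1$. Fix $N$ so large that this is at most $c_3/2$, and that appending a block to any word $w$ at least halves $|g_w'(0)|$.

Since $|Q-e^{-\mathbf i\psi}|^2\le2\Delta$, we get $\Delta\ge2c_2:=c_3^2/32$ at $z$ or at $z'$. That point is $g_{wv}(0)$, with $v=a_*^i$ or $v=a_*^iv'$. Appending $j$ copies of $a_*$ to $v$ does not move the point, and makes the Euclidean diameter of $g_{wv}(U)$ at most $Cr|\lambda_*|^{-j}$. By (A.1), a bounded number of copies ensures $\Delta\ge c_2$ on this set. Further copies bring all these words to a common length $M_0N$. This proves the claim.

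Now let $\|u\|_\infty+|\xi|^{-1}\|\nabla u\|_\infty\le1$, so that the constant $1$ dominates $u$. Apply Claim 1 $M$ times, and let $\Delta_j$ be the function $\Delta$ used at step $j$. For $z\in U$, unwinding the recursion gives
$$|\mathcal L^{MN}u(z)|^2\le\mathbb E\prod_{j:\,w_j=\mathbf a}\bigl(1-\beta\Delta_j(g_{w_{j+1}\cdots w_M}(z))\bigr).\tag{A.2}$$
Here the sequence of blocks $(w_1,\dots,w_M)$ has probability $p_{w_1\cdots w_M}(z)$, and the functions $\Delta_j$ are not random. By (5.2), a prefix $w$ has probability $\sum_{w'}p_w(g_{w'}(z))p_{w'}(z)\asymp p_w(0)$. Consequently,
$$\mathbb P(\text{the next blocks form the word }v\mid w_1,\dots,w_k)\asymp p_v(0).\tag{A.3}$$

Put $\rho(j,k)=|g'_{w_{j+1}\cdots w_k}(0)|$ for $1\le j\le k\le M$, so that $\rho(j,j)=1$. This quantity is at least halved when $k$ increases or $j$ decreases by one. Let $K'=1+\log_2K$. Then the relation $r\le\rho(j,k)\le Kr$ pairs each $j$ with at most $K'$ indices $k$, and each $k$ with at most $K'$ indices $j$.

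Call $k\le M-M_0$ *ready* if it is paired with some $j$ for which $w_j=\mathbf a$. This depends only on $w_1,\dots,w_k$. Let $\mathsf R$ be the number of ready indices.

*Claim 3.* For a suitable constant $K$ there is $c_4>0$ such that $\mathbb P(\mathsf R<c_4M)\le Ce^{-cM}$ whenever $M\ge C\log(2+|\xi|)$.

For a block $w$, let $\ell(w)=-\log|g_w'(0)|\le Cn_w$. Given $j\le M-M_0-\log_2(1/r)-1$, let $k$ be the largest index with $\rho(j,k)\ge r$. Then $k<M-M_0$, and by (4.3),
$$r\le\rho(j,k)\le Ce^{\ell(w_{k+1})}r.$$
For a given $k$, this holds for at most $C\ell(w_{k+1})$ values of $j$. If $j$ and $k$ are not paired, then $\ell(w_{k+1})>\log(K/C)$. Therefore
$$K'\mathsf R\ge\operatorname{card}\{j:w_j=\mathbf a\}-C\sum_{k=1}^M\ell(w_k)\mathbf 1_{\{\ell(w_k)>\log(K/C)\}}-\bigl(M_0+\log_2(1/r)+2\bigr),$$
with $C$ independent of $K$.

By (A.3), each block equals $\mathbf a$ with conditional probability at least some constant $4c_5>0$. So the first term is at least $3c_5M$, outside an event of probability at most $e^{-cM}$.

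By (A.3) and (5.2), for a fixed small $c>0$, the conditional expectation of
$$\exp\bigl(c\,\ell(w_k)\mathbf 1_{\{\ell(w_k)>\log(K/C)\}}\bigr)$$
given the preceding blocks tends uniformly to $1$ as $K\to\infty$. By Markov's inequality we can fix $K$ so that the second term is at most $c_5M$, outside an event of probability at most $e^{-cM}$.

The last term is at most $c_5M$ when $M\ge C\log(2+|\xi|)$. The claim follows with $c_4=c_5/K'$.

For a ready index $k$, let $j$ be the largest index paired with it such that $w_j=\mathbf a$. Let $v\in\mathcal V$ be given by Claim 2 for $\Delta_j$ and the word $w_{j+1}\cdots w_k$. Call $k$ *successful* if $w_{k+1}\cdots w_{k+M_0}=v$. In that case the $j$-th factor in (A.2) is at most $1-\beta c_2$. If $\mathsf S$ denotes the number of successful indices, the product in (A.2) is thus at most $\exp(-\beta c_2\mathsf S/K')$.

Let $\mathsf R_i$ and $\mathsf S_i$ count the ready and the successful indices congruent to $i$ modulo $M_0$. The blocks $w_1,\dots,w_k$ determine the outcome at all earlier indices in the class of $k$. By (A.3), given these blocks, a ready $k$ is successful with probability at least some $c_6>0$. Define $c_7>0$ by $e^{-c_7}=1-c_6(1-e^{-1})$. Successive conditioning gives
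$$\mathbb E\exp(c_7\mathsf R_i-\mathsf S_i)\le1.$$
If $\mathsf R\ge c_4M$, then $\mathsf R_i\ge c_4M/M_0$ for some $i$. By Markov's inequality and Claim 3, $\mathsf S\ge c_4c_7M/(2M_0)$ outside an event of probability $O(e^{-cM})$. Hence (A.2) gives
$$\|\mathcal L^{MN}u\|_\infty\le Ce^{-cM}\qquad\text{for }M\ge C\log(2+|\xi|).$$

The operator $\mathcal L$ does not increase the supremum norm. So $\|\mathcal L^mu\|_\infty\le Ce^{-cm}$ for all $m\ge C'\log(2+|\xi|)$, with a suitable $C'$. For smaller $m$ we have $\|\mathcal L^mu\|_\infty\le1\le(2+|\xi|)e^{-m/C'}$. Since $|\xi|\ge b_0$, the theorem follows. ∎

## References

[Al] J. F. Alves, *SRB measures for non-hyperbolic systems with multidimensional expansion*, Ann. Sci. École Norm. Sup. 33 (2000).

[AGY] A. Avila, S. Gouëzel, J.-C. Yoccoz, *Exponential mixing for the Teichmüller flow*, Publ. Math. IHÉS 104 (2006).

[ARW] A. Algom, F. Rodriguez Hertz, Z. Wang, *Spectral gaps and Fourier decay for self-conformal measures in the plane*, arXiv:2407.11688.

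[BDM] F. Berteloot, C. Dupont, L. Molino, *Normalization of bundle holomorphic contractions and applications to dynamics*, Ann. Inst. Fourier 58 (2008).

[BJ] O. Bandtlow, O. Jenkinson, *On the Ruelle eigenvalue sequence*, Ergodic Theory Dynam. Systems 28 (2008).

[DDK] H. de Thélin, T.-C. Dinh, L. Kaufmann, *Exponential equidistribution of periodic points for endomorphisms of $\mathbb P^k$*, preprint (2025).

[Dob] N. Dobbs, *Nice sets and invariant densities in complex dynamics*, Math. Proc. Cambridge Philos. Soc. 150 (2011).

[Dol] D. Dolgopyat, *On decay of correlations in Anosov flows*, Ann. of Math. 147 (1998).

[ES] A. Eremenko, S. van Strien, *Rational maps with real multipliers*, Trans. Amer. Math. Soc. 363 (2011); arXiv:0810.2260.

[GV] T. Gauthier, G. Vigny, *Quantitative equidistribution of periodic points for rational maps*, arXiv:2505.02608.

[JX] Z. Ji, J. Xie, *Homoclinic orbits, multiplier spectrum and rigidity theorems in complex dynamics*, Forum Math. Pi 11 (2023).

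[LP] J. Li, W. Pan, *Exponential mixing of geodesic flows for geometrically finite hyperbolic manifolds with cusps*, Invent. Math. 231 (2023).

[LS] Z. Li, X. Shi, *Counting prime orbits in shrinking intervals for expanding Thurston maps*, arXiv preprint (2025).

[Ly] M. Lyubich, *Entropy properties of rational endomorphisms of the Riemann sphere*, Ergodic Theory Dynam. Systems 3 (1983).

[MS] N. Makarov, S. Smirnov, *On "thermodynamics" of rational maps I. Negative spectrum*, Comm. Math. Phys. 211 (2000).

[OW] H. Oh, D. Winter, *Prime number theorems and holonomies for hyperbolic rational maps*, Invent. Math. 208 (2017).

[Pi] V. Pinheiro, *Expanding measures*, Ann. Inst. H. Poincaré Anal. Non Linéaire 28 (2011).

[PR] F. Przytycki, J. Rivera-Letelier, *Nice inducing schemes and the thermodynamics of rational maps*, Comm. Math. Phys. 301 (2011); arXiv:0806.4385.

[PRS] F. Przytycki, J. Rivera-Letelier, S. Smirnov, *Equality of pressures for rational functions*, Ergodic Theory Dynam. Systems 24 (2004).

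[PS] V. Petkov, L. Stoyanov, *Distribution of periods of closed trajectories in exponentially shrinking intervals*, Comm. Math. Phys. 310 (2012).

[PU] F. Przytycki, M. Urbański, *Conformal Fractals: Ergodic Theory Methods*, Cambridge University Press, 2010.

[Ri] J. F. Ritt, *Periodic functions with a multiplication theorem*, Trans. Amer. Math. Soc. 23 (1922).

[Ru] D. Ruelle, *Zeta-functions for expanding maps and Anosov flows*, Invent. Math. 34 (1976).

[SS] R. Sharp, A. Stylianou, *Statistics of multipliers for hyperbolic rational maps*, Discrete Contin. Dyn. Syst. 42 (2022); arXiv:2010.15646.

[SUZ] M. Szostakiewicz, M. Urbański, A. Zdunik, *Fine inducing and equilibrium measures for rational functions of the Riemann sphere*, Israel J. Math. 210 (2015).

[Zd] A. Zdunik, *Parabolic orbifolds and the dimension of the maximal measure for rational maps*, Invent. Math. 99 (1990).
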